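\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trans}{{}^t\!}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\title[Willmore spheres and projective planes]{Willmore spheres and projective planes in the 3-sphere with prescribed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

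\begin{abstract}
By a theorem of Bryant, a Willmore sphere in $S^3$ has energy $4\pi n$ and comes from an immersed rational null curve of degree $n$ in the complex quadric. We prove that for $n\ge2$ these curves form an irreducible variety of dimension $n+6$ whenever they exist. Hence the Willmore spheres of any given energy above $4\pi$ form a connected space, of dimension $2n-4$ up to equivalence. We also count the curves with prescribed umbilics, and we show that a Willmore projective plane of energy $4\pi n$ exists exactly when $n=3$ or $n\ge5$.
\end{abstract}
\maketitle

A closed surface in $S^3$ is a Willmore surface if it is a critical point of the energy $\int(1+H^2)\,dA$. Bryant \cite{B84} proved that a Willmore sphere is either round or the compactification of a complete minimal surface in $\R^3$ with $n$ embedded planar ends, in which case its energy is $4\pi n$. This reduces the classification of Willmore spheres to a system of algebraic equations, and leaves the problem of describing the space of solutions for each $n$.

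Earlier work on this problem concerns small $n$ and existence. Bryant \cite{B84,B88} described the spaces for $n=4$ and $6$, and excluded $n=2,3,5,7$; see also \cite{B19,Mi}. Kusner and Schmitt \cite{KS} treated low values of $n$ by a spinor representation. Examples exist for all even $n\ge4$ \cite{B88,K} and all odd $n\ge9$ \cite{PX,He}. To our knowledge, neither the dimension nor the number of components has been determined for general $n$. For projective planes, Bryant and Kusner \cite{B88,K} found the surfaces of least energy $12\pi$, and Kusner gave examples of energy $4\pi n$ for all odd $n\ge3$. We know of no earlier example with $n$ even.

Our starting point is the method by which Rossman, Umehara and Yamada \cite{RUY} classify surfaces of constant mean curvature $1$ in hyperbolic space. They replace a null curve by a Fuchsian equation, and the closing conditions by the vanishing of its log-term coefficients. This gives a polynomial equation for an accessory parameter, and in their treatment of the type $\mathbf O(-2,-4)$ they control its roots through their sum. We replace a Willmore sphere by a Fuchsian equation of fourth order without log-terms, whose singular points are the umbilics. The accessory parameters of such equations are known to be the eigenvalues of the Gaudin Hamiltonians of $\mathfrak{so}_5$. We show that these eigenvalues are branches of a single algebraic function, and the decisive step is again a computation of sums of roots.

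Section~\ref{sec:summary} states the results, and Section~\ref{sec:prelim} sets up the differential equation. In Section~\ref{sec:local} we prove that the polynomials which govern its degenerations are irreducible. Spheres are treated in Section~\ref{sec:spheres} and projective planes in Section~\ref{sec:rp2}. Appendix~\ref{app} contains a lemma on lattice paths.

\section{Summary of the results}\label{sec:summary}

Give $\C^4=\C^2\oplus\C^2$ the symplectic form $\sigma((\xi,\eta),(\tilde\xi,\tilde\eta))=\trans\xi\tilde\eta-\trans\eta\tilde\xi$, and let $Q^3$ be the variety of Lagrangian planes. The graphs of symmetric matrices $S$ form an affine chart, and the Pl\"ucker coordinates $[1:S:\det S]$ embed $Q^3$ as a quadric in $\CP^4$. The group $G=\operatorname{Sp}(4,\C)$ acts transitively, and $\operatorname{Aut}Q^3=G/\{\pm1\}$. A holomorphic curve in $Q^3$ is \emph{null} if its derivative has rank at most one, that is, $\det dS=0$ in the chart. In terms of
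\[
 \Phi=(S_{11}-S_{22},\ i(S_{11}+S_{22}),\ 2S_{12})
\]
this says $d\Phi\cdot d\Phi=0$.

For $n\ge2$, let $\cN_n$ be the variety of null immersions $\Lambda\colon\CP^1\to Q^3$ of degree $n$. Let $\cM_n\subset\cN_n$ be the open subset where the first Pl\"ucker coordinate has $n$ simple zeros. Equivalently, $\Phi$ is a meromorphic null immersion with $n$ simple poles. The maps $\Re\Phi$ with $\Lambda\in\cM_n$ are exactly the complete conformal minimal immersions of genus zero with $n$ embedded planar ends.

\begin{fact}[\cite{B84}]\label{fact:bryant}
For $\Lambda\in\cM_n$, the map $\Re\Phi$ extends to a Willmore immersion $\CP^1\to S^3=\R^3\cup\{\infty\}$ of energy $4\pi n$. Every conformal Willmore immersion $\CP^1\to S^3$ that is not round is of this form, up to a M\"obius transformation of $S^3$.
\end{fact}

A \emph{weight} is a pair of integers $\lambda=(a,b)$ with $a\ge b\ge0$. A \emph{step} from one weight to another adds $\pm e_1=(\pm1,0)$, $\pm e_2=(0,\pm1)$ or $0$, where the step $0$ is allowed only if $b>0$. A \emph{closed path} is a sequence of steps from $(0,0)$ to $(0,0)$. Let $N_k$ be the number of closed paths of length $k$.

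\begin{theorem}\label{thm:main}
The variety $\cN_n$ is empty for $n=2,3,5,7$. For every other $n\ge2$ the following hold.
\begin{enumerate}
\item $\cN_n$ is irreducible of dimension $n+6$.
\item Each $\Lambda\in\cN_n$ has a $G$-invariant \emph{umbilic divisor} of degree $n-4$ on $\CP^1$. A generic divisor of this degree belongs to exactly $N_{n-4}$ orbits of $G$.
\end{enumerate}
\end{theorem}

The list of exceptional degrees is not new, but it comes out of the same proof: $N_k=0$ only for $k=1,3$. The first cases are shown in Table~\ref{tab}.

\begin{table}[ht]
\begin{tabular}{|l||c|c|c|c|c|c|c|c|c|}
\hline
Energy$/4\pi$ & 4&5&6&7&8&9&10&11&12\\ \hline\hline
Orbits with given generic umbilics &1&0&1&0&3&1&15&15&105\\ \hline
Real dimension of the moduli space &4&--&8&--&12&14&16&18&20\\ \hline
\end{tabular}
\medskip
\caption{Willmore spheres of low energy.}\label{tab}
\end{table}

\begin{theorem}\label{thm:willmore}
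Let $n\ge4$, $n\ne5,7$. The space of Willmore immersions $S^2\to S^3$ of energy $4\pi n$ is path-connected in the $C^\infty$ topology. Modulo M\"obius transformations and reparametrizations, it has real dimension $2n-4$.
\end{theorem}

In particular, every Willmore sphere that is not round can be turned inside out through Willmore immersions.

\begin{theorem}\label{thm:rp2}
A Willmore immersion $\RP^2\to S^3$ of energy $4\pi n$ exists if and only if $n=3$ or $n$ is an integer $\ge5$.
\end{theorem}

There is also a consequence in the setting of \cite{RUY}. A meromorphic null immersion $F\colon\CP^1\to\operatorname{SL}(2,\C)$ with $n$ simple poles gives a complete surface $FF^*$ of mean curvature $1$ in $H^3$. Its ends are smooth in the sense of Bohle and Peters \cite{BP}, who determined the possible $n$.

\begin{corollary}\label{cor}
For $n\ge4$, $n\ne5,7$, these maps $F$ form an irreducible variety of dimension $n+6$. In particular, the corresponding surfaces form a connected family.
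\end{corollary}

We do not decide whether $\cN_n$ is smooth, and we do not count the components of the spaces of projective planes.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k=n-4$, and a prime denotes $d/dz$.

\subsection*{The spinor representation}
We recall the description of $\cM_n$ used in \cite{B88,KS}. Let $\Lambda\in\cN_n$. By Kleiman's transversality theorem \cite{Kl}, for $g$ in a Zariski dense open subset of $G$ the curve $g\Lambda$ lies in $\cM_n$ and its poles $p_1,\dots,p_n$ lie in $\C$. Assume that $\Lambda$ itself has this property, and put $\tau=\prod(z-p_j)$.

The symmetric polynomial matrix $\tau^2S'$ has degree at most $2n-2$ and has rank one at every point of $\C$. Hence
\[
 S'=s\,\trans s,\qquad s=\begin{pmatrix}s_1\\ s_2\end{pmatrix}=\sum_{j=1}^n\frac{c_j}{z-p_j},\qquad c_j\in\C^2\setminus\{0\}.
\]
The residues of $S'$ vanish if and only if $s$ has no constant term at any $p_j$, that is,
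\begin{equation}\label{eq:planar}
 \sum_{l\ne j}\frac{c_l}{p_j-p_l}=0\qquad(j=1,\dots,n).
\end{equation}
The $c_j$ span $\C^2$, since otherwise $\Lambda$ would be an unbranched cover of a line of degree $n\ge2$.

\begin{lemma}\label{lem:dim}
Every irreducible component of $\cN_n$ has dimension at least $n+6$.
\end{lemma}

\begin{proof}
A component is $G$-invariant, so it contains a curve as above that lies on no other component. Write \eqref{eq:planar} as $Ac=0$, where $A$ is a skew-symmetric $n\times n$ matrix and $c$ is an $n\times2$ matrix of rank $2$. The matrix $d=Ac$ always satisfies $\trans c\,d+\trans d\,c=0$, which is three independent linear conditions. So \eqref{eq:planar} amounts locally to $2n-3$ equations in the $3n+3$ unknowns $(p,c,S(\infty))$. Nearby solutions give elements of $\cN_n$, and this map is finite-to-one.
\end{proof}

\subsection*{The differential equation}
Put $q=s_1s_2'-s_2s_1'\not\equiv0$. Up to a constant factor, $q\,dz^2$ is the Hopf differential of $\Re\Phi$. By \eqref{eq:planar}, $q$ has at most simple poles, and $q=O(z^{-4})$ at $\infty$. Thus $q=T/\tau$ with $\deg T\le k$; in particular $\cN_2=\cN_3=\emptyset$. The \emph{umbilic divisor} is the divisor of $T$, regarded as a binary form of degree $k$.

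Let $\xi=\trans(s_2,-s_1)$ and $\gamma=(\xi,S\xi)$. Since $\trans s\,\xi=0$ and $\trans s\,\xi'=q$,
\[
 \gamma'=(\xi',S\xi'),\qquad \gamma''=(\xi'',S\xi''+qs).
\]
Hence the rational curve $y=\gamma/q$ satisfies
\begin{equation}\label{eq:y}
 \Lambda=\langle y,y'\rangle,\qquad \sigma(y,y')=0,\qquad \sigma(y',y'')=1 .
\end{equation}
These conditions determine $y$ up to sign, because $y$ spans the kernel of $d\Lambda$. So $y$ is defined for every $\Lambda\in\cN_n$, compatibly with the action of $G$. Under M\"obius changes of $z$ it transforms as a $(-3/2)$-form; for example, $z^3y(-1/z)$ corresponds to $\Lambda(-1/z)$.

We shall use two properties of $y$.
\begin{itemize}
\item[(a)] $Ty=\tau\gamma$ is a polynomial of degree at most $n-1$. Indeed, at $p_j$ the residue of $S$ is $-c_j\trans c_j$, which kills the value of $\tau\xi$.
\item[(b)] $T\,y\wedge y'=\tau\cdot(1,S,\det S)$ is a vector of binary forms of degree $n$ without common zero. In particular, the umbilic divisor is $G$-invariant.
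\end{itemize}

Differentiating \eqref{eq:y}, and putting $U=\sigma(y'',y''')$, we obtain
\begin{equation}\label{eq:gram}
 \bigl(\sigma(y^{(i)},y^{(j)})\bigr)_{0\le i,j\le3}=
 \begin{pmatrix}0&0&0&-1\\0&0&1&0\\0&-1&0&U\\1&0&-U&0\end{pmatrix}.
\end{equation}
So the Wronskian of $y$ is a nonzero constant, and $y$ solves an equation of fourth order with no term in $y'''$. By \eqref{eq:gram}, $\sigma(y',y'''')=-U$ and $\sigma(y'',y'''')=U'$. The equation is therefore self-adjoint:
\begin{equation}\label{eq:ode}
 \cD y=y''''+(Uy')'+Wy=0 .
\end{equation}
Conversely, for any operator of the form \eqref{eq:ode}, a fundamental system that satisfies \eqref{eq:gram} at one point satisfies it everywhere. These systems form one orbit of $G$. So $\cD=\cD_\Lambda$ determines the orbit of $\Lambda$, and the stabilizer of $\Lambda$ is $\{\pm1\}$.

Let $\cS$ be the solution space of $\cD_\Lambda$. By (a), $T\cS$ is a $4$-dimensional space of polynomials of degree at most $n-1$, and its Wronskian is a constant multiple of $T^4$. Only finitely many such spaces have a given Wronskian \cite{EH}. This has two consequences.

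\begin{lemma}\label{lem:finite}
Each divisor is the umbilic divisor of at most finitely many $G$-orbits in $\cN_n$. A space of polynomials whose Wronskian is a monomial is spanned by monomials.
\end{lemma}

\begin{proof}
The space $T\cS$ determines $\cD_\Lambda$, which proves the first claim. For the second, the connected group of maps $z\mapsto az$ acts on the finite set of spaces with the given Wronskian, so it fixes each of them.
\end{proof}

For distinct $z_1,\dots,z_k\in\C$, let $\Op(z_1,\dots,z_k)$ be the set of operators \eqref{eq:ode} on $(-3/2)$-forms with the following properties. Their only singular points on $\CP^1$ are the $z_j$. Each $z_j$ is a regular singularity with exponents $-1,1,2,4$, and all log-term coefficients vanish.

\begin{proposition}\label{prop:dict}
The map $\Lambda\mapsto\cD_\Lambda$ is a bijection from the set of $G$-orbits in $\cN_n$ with umbilic divisor $z_1+\dots+z_k$ onto $\Op(z_1,\dots,z_k)$.
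\end{proposition}

\begin{proof}
Away from the $z_j$, the curve $y$ is holomorphic with nonzero Wronskian, so $\cD_\Lambda$ is regular there. At $z_j$ all solutions are meromorphic. Hence there are no log-terms, and the exponents are distinct integers $r_1<r_2<r_3<r_4$. By self-adjointness they are symmetric under $r\mapsto3-r$. By (a), $r_1\ge-1$. The order of $y\wedge y'$ is $r_1+r_2-1$, and by (b) it is $-1$. So the exponents are $-1,1,2,4$.

Conversely, let $\cD\in\Op(z_1,\dots,z_k)$, and take a fundamental system $y$ satisfying \eqref{eq:gram}. It is rational, and $\Lambda=\langle y,y'\rangle$ is a null curve in $Q^3$. The $(-2)$-form $y\wedge y'$ has $k$ simple poles and no zeros, so $\Lambda$ has degree $k+4$. At regular points $\Lambda$ is immersed, since $y''\notin\Lambda$. At $z_j$, the Wronskian of the solutions with exponents $-1,1$ has order $-1$, and that of the solutions with exponents $-1,2$ has order $0$. Their ratio has a simple zero, so $\Lambda$ is immersed there too.
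\end{proof}

\subsection*{The accessory parameters}
Let $V=\C^5$ be the vector representation of $\mathfrak{so}_5$. On $V\otimes V$, let $P$ be the flip and let $E$ be five times the projection onto the invariant line. The Casimir tensor acts by $\Omega=P-E$, with eigenvalues $1,-1,-4$. The Gaudin Hamiltonians
\[
 H_i=\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j}\qquad(i=1,\dots,k)
\]
are commuting operators on $\cI_k=(V^{\otimes k})^{\mathfrak{so}_5}$, and $\sum H_i=0$.

The operators \eqref{eq:ode} are the opers for $\mathfrak{sp}_4$, the Langlands dual of $\mathfrak{so}_5$. The exponents $\frac32\pm\frac52$, $\frac32\pm\frac12$ correspond to the highest weight of $V$. We use the following case of a theorem of Rybnikov \cite{R}, which builds on \cite{FFR,F}. A version for spaces of polynomials is given in \cite{LMV}.

\begin{fact}\label{fact:gaudin}
For any distinct $z_1,\dots,z_k\in\C$, the $H_i$ lie in a commutative algebra of operators on $\cI_k$ whose joint eigenvalues are in bijection with $\Op(z_1,\dots,z_k)$. If $h_i$ is the eigenvalue of $H_i$, the corresponding operator has
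\begin{equation}\label{eq:U}
 U=-\sum_{i=1}^k\left(\frac4{(z-z_i)^2}+\frac{2h_i}{z-z_i}\right).
\end{equation}
\end{fact}

In particular, if the $H_i$ have $\dim\cI_k$ distinct joint eigenvalues, these label the elements of $\Op(z_1,\dots,z_k)$.

Let $V_\lambda$ be the irreducible representation of highest weight $\lambda=(a,b)$. Its Casimir eigenvalue is $C_\lambda=a(a+3)+b(b+1)$. The product $V_\lambda\otimes V$ is the direct sum of the $V_\mu$ over all steps $\lambda\to\mu$. On $V_\mu$ the Casimir tensor acts by the \emph{content} of the step,
\[
 x=\tfrac12(C_\mu-C_\lambda-4).
\]
The contents are as follows.
\begin{equation}\label{eq:contents}
\begin{array}{c|ccccc}
\text{step}&-e_1&-e_2&0&e_2&e_1\\ \hline
\text{allowed if}&a>b&b>0&b>0&a>b&\text{always}\\
x+2&-a-1&-b&0&b+1&a+2
\end{array}
\end{equation}
Thus $\cI_k$ has a basis indexed by closed paths, and $\dim\cI_k=N_k$. The operator $X_i=\sum_{j<i}\Omega_{ij}$ acts on this basis by the content of the $i$-th step; compare \cite{N}. Different steps from the same weight have different contents, so the $X_i$ have $N_k$ distinct joint eigenvalues.

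\section{Irreducibility of the local problem}\label{sec:local}

Fix weights $\lambda,\nu$ with $M=\operatorname{Hom}_{\mathfrak{so}_5}(V_\nu,V_\lambda\otimes V\otimes V)\ne0$. Number the three factors $0,1,2$, and put
\[
 X=\Omega_{01},\qquad \tilde X=\Omega_{02}+\Omega_{12},\qquad \Omega=\Omega_{12}=P-E .
\]
The space $M$ has a basis indexed by the paths $\lambda\to\mu\to\nu$. On it, $X$ and $\tilde X$ act by the contents of the two steps. All the representations involved are real orthogonal representations of $\operatorname{SO}(5)$, so we may assume that these operators are real symmetric matrices. Since $\Omega_{02}=PXP$ and $EP=E$, we have
\begin{equation}\label{eq:brauer}
 X+\tilde X=\tfrac12(C_\nu-C_\lambda)-4,\qquad \tilde XP-PX=1-E .
\end{equation}

\begin{proposition}\label{prop:local}
The polynomial $\det(h-X-t\Omega)$ is irreducible in $\C[h,t]$. If $\nu=\lambda$, its roots $h$ are simple for every real $t$.
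\end{proposition}

\begin{proof}
We may assume $\dim M>1$.

\subsection*{The case $\nu\ne\lambda$}
Here $E=0$ and $\dim M=2$. The two paths consist of the same two steps in opposite orders, and the content of each step does not depend on the order.

Suppose that the polynomial is reducible. Then its discriminant in $h$ is a square. Since $X$ is diagonal with distinct entries, this forces $P$ to be diagonal. By \eqref{eq:brauer} we get $\tilde X-X=P$, so the contents of the two steps differ by $1$. By \eqref{eq:contents}, this happens only for $b=1$ and the steps $0$ and $-e_2$. But then $-e_2$ followed by $0$ is not a path, a contradiction.

\subsection*{The case $\nu=\lambda$}
Put $Y=X+2$. Then \eqref{eq:brauer} gives
\begin{equation}\label{eq:Y}
 YP+PY=E-1,\qquad Y+\Omega=-PYP .
\end{equation}
The operator $E$ has rank one, with image spanned by the map $v\mapsto v\otimes\omega$, where $\omega\in V\otimes V$ is the invariant tensor. This map has a nonzero component along every $\mu$, so $E$ kills no basis vector.

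Suppose that $Y+t\Omega$ has a multiple eigenvalue $h$ for some real $t$. Then it has an eigenvector $\psi$ with $E\psi=0$. By \eqref{eq:Y},
\[
 h^2\psi=(Y+tP)^2\psi=(Y^2-t+t^2)\psi .
\]
By \eqref{eq:contents}, $Y^2$ has simple spectrum. So $\psi$ is a multiple of a basis vector, a contradiction. Hence the eigenvalues of $Y+t\Omega$ are continuous functions $h_1(t)<\dots<h_m(t)$ on $\R$, where $m=\dim M$ is $3$ or $5$.

The values $h_j(0)$ are listed in \eqref{eq:contents}, and $h_j(1)=-h_{m+1-j}(0)$ by \eqref{eq:Y}. Also $\tr\Omega=-2\tr Y=-4$. So $\Omega$ has the eigenvalue $-4$ once and the eigenvalues $\pm1$ equally often. These eigenvalues are the limits of $h_j(t)/t$. They occur in increasing order as $t\to+\infty$, and in decreasing order as $t\to-\infty$. Put
\[
 d_j^\pm=\lim_{t\to\pm\infty}\frac{h_j(t)}t-\bigl(h_j(1)-h_j(0)\bigr).
\]
Then we find:
\[
\begin{array}{c|c|c|c}
 &h_j(1)-h_j(0)&d^+_j&d^-_j\\ \hline
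a>b>0&(-1,-1,0,-1,-1)&(-3,0,-1,2,2)&(2,2,-1,0,-3)\\
a>b=0&(-1,-2,-1)&(-3,1,2)&(2,1,-3)\\
a=b>0&(-2,0,-2)&(-2,-1,3)&(3,-1,-2)
\end{array}
\]

A monic factor of $\det(h-Y-t\Omega)$ has, for all real $t$, the roots $h_j(t)$ with $j$ in a fixed set $J$. Their sum is a polynomial in $t$ of linear growth, so it is affine. Therefore
\[
 \sum_{j\in J}d_j^+=\sum_{j\in J}d_j^-=0 .
\]
In the last two rows, no proper nonempty $J$ satisfies this. In the first row, the condition on $d^+$ leaves only $J=\{2\}$ and its complement, and the condition on $d^-$ excludes both.
\end{proof}

\section{Willmore spheres}\label{sec:spheres}

We now let the umbilics separate into different scales. This degeneration is standard for Gaudin models. In \cite{HKRW} it is used to compute the monodromy over the real locus, whereas we need the complex monodromy.

Put $u_i=z_i/z_{i+1}$ for $1\le i<k$. The operators
\[
 K_i=z_iH_i=\sum_{j\ne i}\frac{z_i}{z_i-z_j}\,\Omega_{ij}
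\]
are rational in $u\in\C^{k-1}$ and regular at $u=0$, where $K_i=X_i$. Let $\cU\subset\C^{k-1}$ be the Zariski open set where they are regular and have $N_k$ distinct joint eigenvalues. It contains $0$. The joint eigenvalues form an unramified covering of $\cU$, and the sheets over $0$ are labelled by the closed paths.

\begin{proposition}\label{prop:cover}
If $k\ge2$ and $N_k>0$, this covering is connected.
\end{proposition}

\begin{proof}
Restrict to the $i$-th coordinate axis, and put $t=u_i/(u_i-1)$. There
\[
 K_i=X_i+t\,\Omega_{i,i+1},\qquad K_{i+1}=X_{i+1}-t\,\Omega_{i,i+1},\qquad K_j=X_j\quad(j\ne i,i+1).
\]
Fix all vertices of a closed path $(\lambda_0,\dots,\lambda_k)$ except $\lambda_i$. The resulting paths span an invariant subspace, isomorphic to the space $M$ of Section~\ref{sec:local} with $\lambda=\lambda_{i-1}$ and $\nu=\lambda_{i+1}$. On this subspace $K_i=X+t\Omega$, while $K_i+K_{i+1}$ and the other $K_j$ are scalars.

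By Proposition~\ref{prop:local}, the corresponding sheets are connected to each other over the part of the axis that lies in $\cU$. So two paths that differ at one vertex label sheets of the same component. Lemma~\ref{lem:paths} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have seen that $\cN_2$ and $\cN_3$ are empty. For $k=0$ the only operator is $d^4/dz^4$, so $\cN_4$ is a single orbit, of dimension $10$. Let $k\ge1$.

Let $Z$ be the set of divisors $z_1+\dots+z_k$ with distinct $z_i\in\C\setminus\{0\}$ for which the $H_i$ have $N_k$ distinct joint eigenvalues. It is a dense Zariski open subset of the $k$-dimensional space of divisors. Let $\cN^\circ\subset\cN_n$ be the set of curves with umbilic divisor in $Z$.

All orbits have dimension $10$. By Lemma~\ref{lem:finite}, $\cN_n\setminus\cN^\circ$ has dimension at most $k+9$. By Lemma~\ref{lem:dim}, every component of $\cN_n$ has dimension at least $k+10$. Hence $\cN^\circ$ is dense in $\cN_n$.

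By Proposition~\ref{prop:dict} and Fact~\ref{fact:gaudin}, each divisor in $Z$ belongs to exactly $N_k$ orbits. This proves (2). It also shows that $\cN_n$ is empty exactly when $N_k=0$, that is, for $k=1,3$.

Suppose $N_k>0$. Let $\tilde Z$ be the variety of unordered sets $\{(z_i,h_i)\}$, where $\sum z_i\in Z$ and $(h_i)$ is a joint eigenvalue of the $H_i$. A connected unramified covering of $\cU$ is irreducible, and it remains so over any Zariski open subset. So Proposition~\ref{prop:cover} shows that $\tilde Z$ is irreducible, of dimension $k$.

The poles and residues of $U$ define a morphism $\cN^\circ\to\tilde Z$, whose fibers are single orbits. Each component of $\cN^\circ$ is a union of orbits and has dimension at least $k+10$. Its image therefore contains a dense open subset of $\tilde Z$, and its dimension is exactly $k+10$. Any two components then contain all the fibers over a common dense open set, so they coincide.
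\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:willmore}]
The set $\cM_n$ is a nonempty Zariski open subset of an irreducible variety, so it is path-connected. Write $\Lambda=[A_0:A:A_4]=[1:\Phi:\Phi\cdot\Phi]$ with polynomial coordinates. In the light cone model of $S^3$, the compactification of $\Re\Phi$ is
\[
 \Bigl[\,|A_0|^2:\Re(\bar A_0A):\tfrac12\bigl(\Re(\bar A_0A_4)+|A|^2\bigr)\Bigr].
\]
This vector never vanishes, because $A\ne0$ at the zeros of $A_0$. So the compactification depends continuously on $\Lambda$ in the $C^\infty$ topology.

By uniformization and Fact~\ref{fact:bryant}, every Willmore immersion of energy $4\pi n$ has the form $m\circ\Re\Phi\circ\varphi$. Here $m$ is a M\"obius transformation and $\varphi$ is an orientation-preserving diffeomorphism. A Euclidean reflection of $\Re\Phi$ again comes from $\cM_n$, so we may assume that $m$ preserves orientation. The groups of such $m$ and such $\varphi$ are path-connected \cite{Sm}. This proves the first claim.

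The maps $\Re\Phi$ depend on $2(n+6)-3$ real parameters. The point $\infty$ is the only point common to all the mean curvature spheres, since a nonplanar minimal surface is not a cone. So two of these maps are equivalent exactly when they differ by a similarity of $\R^3$ and a conformal or anticonformal change of $z$. This group has dimension $7+6$. Its stabilizers are finite, because they permute the $n\ge4$ ends. The quotient thus has dimension $2n-4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The group $\operatorname{SL}(2,\C)$ is the complement of a smooth hyperplane section of $Q^3$, and the two notions of null curve agree. The maps $F$ are the elements of $\cN_n$ transverse to this section. They form a Zariski open subset, which is nonempty by \cite{Kl}.
\end{proof}

\section{Willmore projective planes}\label{sec:rp2}

Let $I(z)=-1/\bar z$ be the antipodal map, and put
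\[
 (Jf)(z)=z^3\,\overline{f(-1/\bar z)} .
\]
The operator $J$ is antilinear, and $J^2=-1$. The solution space $\cS$ of \eqref{eq:ode} carries the symplectic form
\[
 B(f,g)=f'''g-f''g'+f'g''-fg'''+U(f'g-fg').
\]
We call $\cD$ \emph{symmetric} if $J\cS=\cS$. In that case $B(Jf,Jg)=\overline{B(f,g)}$, and $f\mapsto B(f,Jf)$ is a nondegenerate Hermitian form. We call $\cD$ \emph{definite} or \emph{indefinite} according to the type of this form.

\begin{lemma}\label{lem:criterion}
The energy of a Willmore projective plane lies in $4\pi\mathbf Z$. One of energy $4\pi n$ exists if and only if $\cD_\Lambda$ is symmetric and indefinite for some $\Lambda\in\cN_{2n}$.
\end{lemma}

\begin{proof}
By \eqref{eq:gram}, the map $v\mapsto\sigma(v,y)$ identifies $(\C^4,\sigma)$ with $(\cS,B)$. At a regular point $z$ it takes $\Lambda(z)$ to the plane of solutions with $f(z)=f'(z)=0$. So if $\cD_\Lambda$ is symmetric, $J$ induces an antiholomorphic involution $\kappa$ of $Q^3$ with
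\begin{equation}\label{eq:kappa}
 \Lambda\circ I=\kappa\circ\Lambda .
\end{equation}
Conversely, suppose that \eqref{eq:kappa} holds for some antiholomorphic automorphism $\kappa$. The uniqueness of $y$ shows that $Jy$ is a linear transform of $y$. Hence $\cD_\Lambda$ is symmetric and $\kappa$ is induced by $J$.

The fixed points of $\kappa$ are the planes $\langle f,Jf\rangle$ with $B(f,Jf)=0$. They exist exactly in the indefinite case. In that case the isomorphism $\operatorname{Sp}(1,1)\cong\operatorname{Spin}(4,1)$ shows that $\kappa$ is conjugate under $G$ to $\Phi\mapsto\bar\Phi$, whose fixed set is $S^3$.

Now take a Willmore projective plane. Its double cover is not round. By Fact~\ref{fact:bryant}, it is given by $\Re\Phi$ with $\Re\Phi\circ I=\Re\Phi$. The ends come in antipodal pairs, say $n$ pairs, and the energy of the projective plane is $4\pi n$. After adding an imaginary constant to $\Phi$, we have $\Phi\circ I=\bar\Phi$. So $\cD_\Lambda$ is symmetric and indefinite.

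Conversely, in the indefinite case we may assume $\Phi\circ I=\bar\Phi$. The group $\operatorname{Spin}(4,1)$ preserves this condition and is Zariski dense in $G$. So we may also assume $\Lambda\in\cM_{2n}$. Then the compactification of $\Re\Phi$ descends to $\RP^2$.
\end{proof}

\begin{lemma}\label{lem:euler}
Suppose that $\cS$ is spanned by $z^{3/2\pm l_1}$ and $z^{3/2\pm l_2}$, where $l_1>l_2>0$ lie in $\frac12+\mathbf Z$. Then $z^2U=\frac52-l_1^2-l_2^2$, and $\cD$ is symmetric. It is indefinite if and only if $l_1-l_2$ is even.
\end{lemma}

\begin{proof}
We have $\cD z^{3/2+l}=p(l)\,z^{l-5/2}$ with $p(l)=(l^2-l_1^2)(l^2-l_2^2)$. This gives the formula for $U$. Green's formula $g\,\cD f-f\,\cD g=B(f,g)'$ gives $B(z^{3/2+l},z^{3/2-l})=p'(l)$ at the roots of $p$. Since $Jz^r=(-1)^rz^{3-r}$, the four monomials are orthogonal for the Hermitian form. Its value on $z^{3/2\pm l_i}$ is $(-1)^{3/2+l_i}p'(l_i)$. Finally, $p'(l_1)>0>p'(l_2)$.
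\end{proof}

Let $k=2m>0$. For small $\delta>0$, consider the $I$-invariant configuration
\begin{equation}\label{eq:config}
 z_j=\delta^{m+1-j},\qquad z_{k+1-j}=-1/z_j\qquad(j=1,\dots,m).
\end{equation}
As $\delta\to0$ we have $u\to0$. So the elements of $\Op(z_1,\dots,z_k)$ are labelled by closed paths $\pi=(\lambda_0,\dots,\lambda_k)$. For the operator $\cD_\pi$, the number $z_jh_j$ tends to the content $x_j$ of the $j$-th step.

\begin{lemma}\label{lem:limit}
Suppose that $\pi$ is equal to its reverse. Then $\cD_\pi$ is symmetric for small $\delta$. It is indefinite if $\lambda_m=(1,0)$, and definite if $\lambda_m$ is $(0,0)$, $(1,1)$ or $(2,0)$.
\end{lemma}

\begin{proof}
The operator with solution space $J\cS$ also lies in $\Op(z_1,\dots,z_k)$. Under M\"obius maps $U\,dz^2$ is a quadratic differential. So by \eqref{eq:U}, the parameters $\tilde h_j$ of this operator satisfy
\[
 z_{k+1-j}\tilde h_{k+1-j}=-4-\overline{z_jh_j}.
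\]
Reversing a step changes its content from $x$ to $-4-x$. So this operator is labelled by the reverse of $\pi$, and $\cD_\pi$ is symmetric.

We may normalize $T$ so that $T\to z^m$ as $\delta\to0$. Along a subsequence, the spaces $T\cS$ converge in the Grassmannian. By Lemma~\ref{lem:finite}, the limit is spanned by monomials. Hence $\cD_\pi$ converges locally uniformly on $\C\setminus\{0\}$ to an operator as in Lemma~\ref{lem:euler}. The Hermitian forms also converge, and their limit is nondegenerate.

To identify the limit, note that $h_j\to0$ for $j>m$. Since $\sum h_j=0$, also $\sum_{j\le m}h_j\to0$. So \eqref{eq:U} gives
\[
 -z^2U\longrightarrow\sum_{j\le m}(4+2x_j)=C_{\lambda_m}.
\]
Thus $(2l_1)^2+(2l_2)^2=4C_{\lambda_m}+10$. For $\lambda_m=(1,0),(0,0),(1,1),(2,0)$ this number is $26,10,34,50$. The only solutions in distinct odd integers are $(2l_1,2l_2)=(5,1),(3,1),(5,3),(7,1)$, respectively. Now apply Lemma~\ref{lem:euler}.
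\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rp2}]
We apply Lemma~\ref{lem:criterion}, with $k=2n-4$ and $m=n-2$.

\subsection*{The case $n=3$ or $n\ge5$}
There are paths from $(0,0)$ to $(1,0)$ of lengths $1$ and $4$. The second has the steps $e_1,e_2,0,-e_2$. Prefixing copies of the two steps $e_1,-e_1$ gives such a path of every length $m\ge1$ other than $2$. Follow it by its reverse. Lemma~\ref{lem:limit} gives a symmetric indefinite operator, and by Proposition~\ref{prop:dict} it comes from $\cN_{2n}$.

\subsection*{The case $n=1$ or $2$}
We know that $\cN_2$ is empty. For $\cN_4$, the only operator is $d^4/dz^4$. It has $(l_1,l_2)=(\frac32,\frac12)$, so it is definite.

\subsection*{The case $n=4$}
The umbilic divisor of a symmetric operator is $I$-invariant, so it consists of two antipodal pairs. Rotations of $\CP^1$ commute with $J$ and preserve the type.

If the two pairs coincide, we may assume $T=z^2$. By Lemma~\ref{lem:finite}, the operator is as in Lemma~\ref{lem:euler}. At $0$, the form $y\wedge y'$ has order $2-l_1-l_2$, and by (b) this order is $-2$. So $l_1+l_2=4$, the difference $l_1-l_2$ is odd, and the operator is definite.

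Otherwise the four points lie on a great circle, and we may assume that they are real and finite. Identify $\cI_4$ with the space $M$ for $\lambda=\nu=(1,0)$. Since $\Omega_{12}+\Omega_{23}+\Omega_{24}=-4$ on $\cI_4$, the operator $H_2$ has the form $\alpha(X+t\Omega)+\beta$ with $\alpha\ne0$ and $t$ real. By Proposition~\ref{prop:local} it has three distinct eigenvalues.

So $\Op(z_1,\dots,z_4)$ has three elements, distinguished by $h_2$. They vary continuously with the real points $z_j$. Indeed, the Grassmannian is compact, and a limit of such operators again lies in $\Op$ and has the limiting value of $h_2$. Now move one antipodal pair along the circle towards the other. During this motion, neither the symmetry nor the type of any of the three operators can change.

Eventually the configuration is a rotation of \eqref{eq:config} with $\delta$ small. The three closed paths of length $4$ are equal to their reverses, and their middle vertices are $(0,0)$, $(1,1)$ and $(2,0)$. By Lemma~\ref{lem:limit}, all three operators are definite.
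\end{proof}

\appendix
\section{}\label{app}

Call two closed paths \emph{equivalent} if one is obtained from the other by changing one vertex at a time, through closed paths.

\begin{lemma}\label{lem:paths}
Closed paths of length $k\ge0$ exist if and only if $k\ne1,3$. Any two of the same length are equivalent.
\end{lemma}

\begin{proof}
Call a segment $\lambda\to\mu\to\lambda$ a \emph{return}. If it is preceded by a step $\lambda'\to\lambda$, we may replace $\mu$ by $\lambda'$, which creates a return one place earlier. So a path with a return is equivalent to one that consists of the steps $e_1,-e_1$ followed by a closed path of length $k-2$.

Suppose that $k>0$ and that no path in a given class has a return. Interchanging two consecutive steps changes one vertex, provided the result is a path. A step $e_1$ can be interchanged with any preceding step, and a step $-e_1$ with any following step. Likewise, $e_2$ can be interchanged with a preceding $0$, and $-e_2$ with a following $0$. So the class contains a path with steps
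\[
 e_1^{\,p}\ e_2^{\,q}\ 0^{\,r}\ (-e_2)^q\ (-e_1)^p .
\]
Since there is no return, $r=1$, and hence $p\ge q\ge1$.

If $q\ge2$, interchanging the step $0$ with the preceding $e_2$ creates a return. If $q=1$ and $p\ge2$, moving the last $e_1$ past $e_2,0,-e_2$ creates a return. Therefore the path is $\pi_5=(e_1,e_2,0,-e_2,-e_1)$, and $k=5$.

It follows that there are no closed paths of length $1$ or $3$, and that every closed path of length $5$ is equivalent to $\pi_5$. For all other $k>0$, every class contains a path with a return, and the lemma follows by induction on $k$.
\end{proof}

\end{document}
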